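\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
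\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\title[Sobolev instability of one dimensional solutions]{Sobolev instability of every one dimensional solution of the cubic NLS equation on two dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every one dimensional solution of the defocusing cubic NLS equation on the square torus is strongly unstable in $H^s$, for every $s>0$ with $s\neq1$. Arbitrarily close to it in $H^s$ there are data whose $H^s$ norm becomes arbitrarily large. No smallness, non-resonance or linear stability assumption is made. In particular, all finite-gap tori are unstable in $H^s$ for $s>1$, as expected by Guardia, Hani, Haus, Maspero and Procesi. The result holds on all rectangular tori whose squared aspect ratio is rational and, if $s<2$, on all rectangular tori.
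\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the defocusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
-\ii\partial_tu=-\Delta_\omega u+|u|^2u,\qquad \Delta_\omega=\partial_x^2+\omega^2\partial_y^2,\qquad (x,y)\in\T^2=(\R/2\pi\Z)^2 .
\end{equation}
Up to a dilation of $y$, this is the NLS equation on a rectangular torus of aspect ratio $\omega>0$. The solutions that do not depend on $y$ satisfy the completely integrable equation
\begin{equation}\label{NLS1}
-\ii\partial_tq=-\partial_x^2q+|q|^2q,\qquad x\in\T .
\end{equation}
The phase space of \eqref{NLS1} is foliated by invariant tori: the origin, the plane waves, the quasi-periodic finite-gap tori and the tori of infinite dimension. We ask whether a small two dimensional perturbation of such a solution can produce a large Sobolev norm.

The question comes from Bourgain's problem on the growth of Sobolev norms \cite{Bou00}. Mass and energy control the $L^2$ and $H^1$ norms, so growth of any other $H^s$ norm detects a transfer between scales. For the origin, the answer was given by Colliander, Keel, Staffilani, Takaoka and Tao.

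\begin{theorem}[\cite{CKSTT}]\label{thm:CKSTT}
Let $\omega=1$, $s>1$ and $\mu,\cK>0$. Some solution of \eqref{NLS} satisfies $\|u(0)\|_{H^s}\le\mu$ and $\|u(T)\|_{H^s}\ge\cK$ for some $T>0$.
\end{theorem}

Guardia and Kaloshin \cite{GK15} estimated the time $T$, and Guardia \cite{Gua14} allowed a convolution potential. Irrational tori have far fewer resonances \cite{SW}. Giuliani and Guardia \cite{GG} extended Theorem \ref{thm:CKSTT} to tori with well approximable aspect ratio, and Giuliani \cite{Giu} treated convolution potentials in $H^{s_0}$, $s_0>2s$, on these tori.

Hani \cite{Hani} proposed to study the same instability near other solutions, and proved it near plane waves for $0<s<1$. Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} proved it, again for $0<s<1$, near small finite-gap tori with generic support and with actions in a Cantor set. For $s>1$ they obtained amplification from data that are close to the torus only in $L^2$; see also \cite{GS} for plane waves. They expected that instability also holds in $H^s$ for $s>1$, and that smallness is unnecessary \cite[Section 1.4]{GHHMP}. The case $s>1$ is listed as an open problem in \cite{Giu}. The obstruction is that the background shifts the frequency of a mode of size $p$ by about $p^{-2}$. A perturbation that is small in $H^s$ has amplitude $p^{-s}$, and its four-wave interactions, of strength $p^{-2s}$, cannot overcome this shift. In fact, stability holds for long times near most plane waves \cite{FGL} and near suitable small finite-gap tori \cite{MP}.

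The closest work to ours is the recent paper of Chen \cite{Chen}, which solves Bourgain's existence problem on the square torus. For every $s>1$ he constructs arbitrarily small data whose $H^s$ norm tends to infinity. For $s\ge2$ he finds such data near every plane wave. In his mechanism a harmonic of a one dimensional solution couples the three sides of a right triangle of frequencies, and a separate harmonic for each triangle compensates the shift $p^{-2}$. The driving solution is built for this purpose, starting from small actions.

We use the same three-wave coupling. Our aim is to make it work near an \emph{arbitrary} solution of \eqref{NLS1}. There the Fourier coefficients of the background are not given by a small amplitude expansion, and the linearized equation is not known to be reducible or stable.

\subsection{Main results}
For $n=(n^x,n^y)\in\Z^2$ let $|n|_\omega^2=(n^x)^2+\omega^2(n^y)^2$, and let $(\cdot,\cdot)_\omega$ be the associated scalar product. We put $\|u\|_{H^s}^2=\sum_n(1+|n|_\omega^2)^s|\hat u(n)|^2$, and we regard $H^s(\T)$ as the subspace of functions independent of $y$. Smooth data give global smooth solutions \cite{Bou93,BGT}. For $\phi\in L^2(\T)$ we denote by $\mathcal T(\phi)$ the invariant torus of \eqref{NLS1} through $\phi$, that is, the set of functions with the same action variables as $\phi$.

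\smallskip
\noindent\textbf{Notation.} Integrals over tori are normalized. We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. For integer vectors indexed by a finite set, $|k|$ is the $\ell^1$ norm.

\begin{theorem}\label{thm:R}
Let $\omega^2\in\Q$ and $s>0$, $s\ne1$. For every $\phi\in H^s(\T)$ and all $\mu,\cK>0$ there are a smooth solution $u$ of \eqref{NLS} and a time $T>0$ such that
\begin{equation}\label{main}
\|u(0)-\phi\|_{H^s}\le\mu,\qquad \|u(T)\|_{H^s}\ge\cK,\qquad
\sup_{0\le t\le T}\dist_{L^2}\big(u(t),\mathcal T(\phi)\big)\le\mu .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:I}
If $0<s<2$ and $s\neq1$, the conclusion of Theorem \ref{thm:R} holds for every $\omega>0$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:R} settles the problem of \cite{GHHMP,Giu} on the square torus, for all amplitudes, supports and actions, and it also covers tori of infinite dimension. The exponents $s=0,1$ are excluded by the conservation laws. Theorem \ref{thm:I} needs no arithmetic condition on $\omega$.
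\end{remark}

\begin{remark}
On the square torus $\phi$ may be a function of $n\cdot(x,y)$ for any $n\in\Z^2\setminus\{0\}$. To see this, apply Theorem \ref{thm:R} and the symmetry $u\mapsto |n|\,u(|n|^2t,\,n\cdot(x,y),\,n^\perp\cdot(x,y))$. The results pass to higher dimensional tori by adding idle variables.
\end{remark}

\begin{remark}
We obtain arbitrarily large but finite growth, with no bound on $T$ in terms of $\mu$ and $\cK$. At the origin and at plane waves, in the ranges recalled above, the conclusion of \cite{Chen} is stronger. The case $\omega^2\notin\Q$, $s\ge2$ is not covered by our proof.
\end{remark}

The main new step is Proposition \ref{prop:torus}. Near any $\phi$ it produces a finite-gap torus that has many harmonics with prescribed frequencies and prescribed ratios of amplitudes. The difficulty is that a given harmonic could vanish exactly where it becomes resonant. We first move to a time-periodic torus, where Newton's identities show that suitable \emph{powers} of the solution have nonzero resonant harmonics. We then open small gaps at distant sites. By an explicit asymptotic formula, this turns harmonics of the powers into harmonics of the solution itself.

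Two further points concern the long time scale. The resonant torus has slowly rotating angles, which modulate the frequency shifts. We control them by a Diophantine choice of the shape of the triangles. Also, we never reduce the linearized equation. An almost conserved norm is enough.

\subsection{Plan of the paper}
Section \ref{sec:proof} proves both theorems. In Section \ref{sec:Lambda} we construct the set $\Lambda$ of excited modes, and in Section \ref{sec:torus} the driving torus. Section \ref{sec:NF} contains the normal forms for the linearized equation. In Section \ref{sec:model} we derive a finite dimensional model and find a cascading orbit. Section \ref{sec:approx} shows that a true solution follows this orbit. In Section \ref{sec:growth} we fix the parameters and estimate the Sobolev norms.

\section{Proof of main results}\label{sec:proof}

We treat together the two cases
\[
\text{(R)}\quad \omega^2\in\Q,\qquad\qquad \text{(I)}\quad \omega^2\notin\Q\ \text{ and }\ s<2 .
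\]
Let $M(u)=\int|u|^2$. Multiplication by $e^{-2\ii Mt}$ preserves all norms and the tori $\mathcal T(\phi)$, and it turns \eqref{NLS} into
\begin{equation}\label{G}
-\ii\partial_tu=-\Delta_\omega u+\big(|u|^2-2M(u)\big)u .
\end{equation}
We work with \eqref{G} and denote its flow by $\cF^t$.

We use the following facts about the Birkhoff map $\Phi:q\mapsto(\zeta_j)_{j\in\Z}$ of \eqref{NLS1} and its inverse $\Psi$. Here $h^r$ is the sequence space corresponding to $H^r(\T)$. Facts (B1)--(B3) are from \cite{GKbook}, and (B4) is \cite[Corollary 1.1]{KST}. See also \cite[Section 2.1]{Chen} for (B3) and for the normalization.
\begin{itemize}
\item[(B1)] $\Phi:H^r(\T)\to h^r$ is a canonical, real analytic diffeomorphism with real analytic inverse, for every integer $r\ge0$. It fixes $0$, and $d\Phi(0)$ is the Fourier transform.
\item[(B2)] On $h^1$ the Hamiltonian $H=\int|q_x|^2+\frac12|q|^4$ is a real analytic function of the actions $I_j=|\zeta_j|^2$, and $M=\sum_jI_j$.
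\item[(B3)] The map $q\mapsto e^{\ii\varphi}q(\cdot+x)$ corresponds to $\zeta_j\mapsto e^{\ii(\varphi+jx)}\zeta_j$.
\item[(B4)] $\Psi-d\Psi(0)$ is real analytic from $h^1$ to $H^2(\T)$.
\end{itemize}
Thus the one dimensional flow of \eqref{G} is $\zeta_j\mapsto e^{\ii\Omega_jt}\zeta_j$, with $\Omega_j=\partial_{I_j}(H-M^2)$.

Let $S\subset\Z$ be finite and let $\zeta$ be supported in $S$, with $\zeta_j=\sqrt{I_j}e^{\ii\theta_j}$. We write $q_\theta=\Psi(\zeta)\in C^\infty(\T)$ and
\[
Q(\theta)=q_\theta(0)=\sum_{k\in\Z^S}Q_ke^{\ii k\cdot\theta},\qquad \bj=(j)_{j\in S},\qquad \ell(k)=k\cdot\bj,\qquad \cD=-\ii\,\Omega\cdot\partial_\theta .
\]
The dependence on $I$ is understood. By (B3), $q_\theta(x)=Q(\theta+x\bj)$, and $Q_k=0$ unless $\sum_jk_j=1$. We view every function $F$ on $\T^S$ as a function of $x$ in this way. Then $\partial_x=\bj\cdot\partial_\theta$, and the $x$-average $\av F$ is the sum of the harmonics with $\ell(k)=0$. Equation \eqref{G} and (B2) give
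\begin{equation}\label{harm}
\big(k\cdot\Omega-\ell(k)^2\big)Q_k=\big(|Q|^2Q-2MQ\big)_k,\qquad \av{|Q|^2}=M .
\end{equation}
Taking for $k$ the unit vector $\one_j$, we find the well-known expansion $\Omega_j=j^2-I_j+O(|I|^2)$. Hence the analytic function $\det(\partial_{I_l}\Omega_j)_{j,l\in S}$ is nonzero on an open dense subset of $(0,\infty)^S$.

Errors will be measured in the space $\cX$ of functions $u=\sum_mu_m(x)e^{\ii my}$ with
\[
\|u\|_\cX=\sum_{m\in\Z}\|u_m\|_{L^2(\T)}<\infty .
\]

\begin{lemma}\label{lem:flow}
Consider the union of the tori with support in $S$ and actions in a compact set. On a neighborhood of fixed radius of this union in $\cX$, the maps $\cF^t$, $0\le t\le1$, are defined and have uniformly bounded first and second differentials. If a smooth function $U(t)$ stays in this neighborhood and solves \eqref{G} up to an error $\mathcal R$, then $\|\cF^1U(0)-U(1)\|_\cX\lesssim\sup_{[0,1]}\|\mathcal R\|_\cX$.
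\end{lemma}

\begin{proof}
Zygmund's inequality $\|e^{-\ii t\partial_x^2}f\|_{L^4([0,1]\times\T)}\lesssim\|f\|_{L^2}$ \cite{Zyg}, duality and the Christ--Kiselev lemma \cite{CK} show that the one dimensional Duhamel operator maps $L^{4/3}_{t,x}+L^1_tL^2_x$ to $C_tL^2_x\cap L^4_{t,x}$. The dispersion in $y$ only multiplies $u_m$ by a phase. By the inequalities of H\"older and Young, the Duhamel term of \eqref{G} is therefore a bounded trilinear map on $\ell^1_m(C_tL^2_x\cap L^4_{t,x})$.

Write $u=q_{\theta+\Omega t}+w$. On a time interval of length $t_1$, the terms linear in $w$ have norm $O(t_1^{1/4})\|w\|$, because $q_\theta$ is bounded. So for small data the equation for $w$ is solved by contraction, with analytic dependence on the data, on an interval of fixed length. Finitely many iterations give the first claim. The second follows by integrating $\frac{d}{dt}\cF^{1-t}U(t)=d\cF^{1-t}(U(t))[\ii\mathcal R(t)]$.
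\end{proof}

\subsection{The set $\Lambda$}\label{sec:Lambda}
Fix $N\ge2$. The set $\Lambda$ is a chain of $N$ nearly right triangles, and we first describe its limiting shape. For $t_0\in[3,4]$ put $t_{i+1}=t_i+2/t_i$ and
\[
\hat\ta_i=\big((-1)^i,t_i\big)\quad(0\le i\le N),\qquad
\hat\tb_i=\hat\ta_{i+1}-\hat\ta_i=\big(-2(-1)^i,2/t_i\big)\quad(0\le i<N).
\]
Then $\hat\ta_i\cdot\hat\tb_i=0$. The second components of these $2N+1$ vectors are positive and distinct, and
\begin{equation}\label{sizes}
10+4i\le|\hat\ta_i|^2\le17+5i,\qquad 4\le|\hat\tb_i|^2\le5 .
\end{equation}
We also define
\[
h_i(t_0)=|\hat\ta_i|^{-2}+|\hat\tb_i|^{-2}-|\hat\ta_{i+1}|^{-2}=\frac14+\frac{3}{4(1+t_i^2)}-\frac1{1+t_{i+1}^2}.
\]

\begin{lemma}\label{lem:shape}
Property \emph{(P1)} below holds for all but finitely many $t_0$, and \emph{(P2)} holds for almost every $t_0$.
\begin{itemize}
\item[(P1)] Let $\hat n,\hat n'$ be among the above vectors. Then $\hat n\cdot\hat n'=0$ only if $\{\hat n,\hat n'\}=\{\hat\ta_i,\hat\tb_i\}$ for some $i$. If $\hat n\ne\hat n'$, then $(\hat n-\hat n')\cdot\hat n'=0$ only if $\hat n=\hat\ta_{i+1}$ and $\hat n'\in\{\hat\ta_i,\hat\tb_i\}$ for some $i$.
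\item[(P2)] For some $\upsilon>0$ we have $|\sum_ic_ih_i(t_0)|\gtrsim|c|^{-\upsilon}$ for all $c\in\Z^N\setminus\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $t_i\ge3$, the products $\hat\ta_i\cdot\hat\ta_l$ and $\hat\tb_i\cdot\hat\tb_l$ are nonzero. The product $\hat\ta_i\cdot\hat\tb_l=2t_i/t_l-2(-1)^{i+l}$ vanishes only for $i=l$. Also $(\hat\tb_i-\hat\ta_l)\cdot\hat\ta_l<0$, and $(\hat\tb_i-\hat\tb_l)\cdot\hat\tb_l\neq0$ for $i\ne l$. Finally,
\[
(\hat\ta_i-\hat\ta_l)\cdot\hat\ta_l=\begin{cases}t_l(t_i-t_l),\\ t_l(t_i-t_{l+1}),\end{cases}
\qquad
(\hat\ta_i-\hat\tb_l)\cdot\hat\tb_l=\frac2{t_l}\begin{cases}t_i-3t_l-2/t_l& (i+l\text{ even}),\\ t_i-t_{l+1}& (i+l\text{ odd}).\end{cases}
\]
The rational function $t_i-3t_l-2/t_l$ of $t_0$ is not identically zero, because $t_i/t_l\to1$ as $t_0\to\infty$. This proves (P1).

We have $1+t_{i+1}^2=(1+t_i^2)(4+t_i^2)/t_i^2$. Choose a complex $t_0$ with $t_i^2=-4$. There $1+t_l^2\neq0$ for all $l\le i$, since $t_l^2=-1$ would imply $t_i^2=-1$. So $h_i$ has a pole at a point where $h_0,\dots,h_{i-1}$ have none, and the $h_i$ are linearly independent. After clearing denominators, $\sum c_ih_i$ is a polynomial of degree at most some fixed $D$, with norm $\gtrsim|c|$. The set where $|\sum c_ih_i|\le|c|^{-\upsilon}$ thus has measure $\lesssim|c|^{-\upsilon/D}$. For $\upsilon>ND$ the Borel--Cantelli lemma gives (P2).
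\end{proof}

In case (I) the next construction uses the anisotropic scaling of \cite{GG}.

\begin{lemma}\label{lem:Lambda}
Let $\eta_*>0$. There are $t_0$ satisfying \emph{(P1)} and $\eta\in\R$ with $\dist(\eta,\Z)\le\eta_*$ such that the following holds. For every $\tau\in\N$ there are sets $\Lambda=\{\ta_0,\dots,\ta_N,\tb_0,\dots,\tb_{N-1}\}\subset\Z^2$, indexed by a sequence of integers $p\to\infty$, such that:
\begin{itemize}
\item[(i)] $\ta_{i+1}=\ta_i+\tb_i$, and $(n^x,\omega n^y)=p(\hat n+o(1))$ for $n\in\Lambda$;
\item[(ii)] $(\ta_i,\tb_i)_\omega\to R_i:=2\cdot9^i\tau^2+2\eta$;
\item[(iii)] all the $n^y$ are multiples of an integer $G\ge p^{1/2}$.
\end{itemize}
In case \emph{(R)}, moreover, $t_0$ satisfies \emph{(P2)}, $\eta=0$, $(\ta_i,\tb_i)_\omega=R_i$, and the error $o(1)$ in \emph{(i)} is $O(p^{-\beta})$ for some $\beta\in(0,1)$.
\end{lemma}

\begin{proof}
We take $\ta_i=((-1)^ip+3^i\tau,\ \tilde p\rho_i)$ and $\tb_i=\ta_{i+1}-\ta_i$, with an integer $\tilde p$ and rationals $\rho_i$ to be chosen. Then
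\[
(\ta_i,\tb_i)_\omega=2\cdot9^i\tau^2-2p^2+\omega^2\tilde p^{\,2}\rho_i(\rho_{i+1}-\rho_i).
\]

In case (R) fix $t_0$ satisfying (P1) and (P2). For a large integer $B$ put $\rho_0=\lfloor Bt_0/\omega\rfloor/B$ and $\rho_{i+1}=\rho_i+2/(\omega^2\rho_i)$. Then $\omega\rho_i=t_i+O(1/B)$. The $\rho_i$ have a common denominator $D\le B^C$, with an integer $C$ independent of $B$. Take $G=B^C$, $p=\tilde p=DG$ and $\beta=1/(2C)$.

In case (I) fix a rational $t_0$ satisfying (P1), put $\rho_i=t_i$, and let $D$ be a common denominator. By Dirichlet's theorem there are integers $p_1,G\to\infty$ with $|\omega G-p_1|<1/G$. Along a subsequence, $\omega^2G^2-p_1^2$ converges to some $\eta'$. By Weyl's theorem, or trivially if $\eta'$ is rational, there is a positive multiple $c$ of $D$ with $\dist(c^2\eta',\Z)\le\eta_*$. Take $p=cp_1$, $\tilde p=cG$ and $\eta=c^2\eta'$.
\end{proof}

\subsection{The driving torus}\label{sec:torus}
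The $i$-th triangle misses the resonance by $|\ta_i|_\omega^2+|\tb_i|_\omega^2-|\ta_{i+1}|_\omega^2\approx-2R_i$. We now construct a torus that supplies these frequencies.

\begin{proposition}\label{prop:torus}
Let $\phi\in H^s(\T)$, $\mu>0$ and $g_0,\dots,g_{N-1}>0$. There is $\eta_*>0$ with the following property. If $\dist(\eta,\Z)\le\eta_*$, there are $\tau\in\N$, a finite set $S\subset\Z$, distinct sites $d_0,\dots,d_{N-1}\in S$ and vectors $k_0,\dots,k_{N-1}\in\Z^S$ with
\begin{equation}\label{ki}
\ell(k_i)=0,\qquad\sum_{j\in S}(k_i)_j=1,\qquad (k_i)_{d_i}=-1,\qquad (k_i)_{d_l}=0\quad(l\neq i),
\end{equation}
such that for every small $\delta>0$ there are $I^\delta\in(0,\infty)^S$ and $\theta^0\in\T^S$ for which, at $I=I^\delta$:
\begin{itemize}
\item[(a)] $\|q_{\theta^0}-\phi\|_{H^s}\le\mu/2$, $M\sim1$ and $I_{d_i}\lesssim\delta^2$;
\item[(b)] $\det\partial_I\Omega\ne0$ and $k_i\cdot\Omega=-2R_i$, where $R_i=2\cdot9^i\tau^2+2\eta$;
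\item[(c)] $2Q_{k_i}e^{\ii k_i\cdot\theta^0}=\ii\delta(g_i+O(\delta))$;
\item[(d)] $|k\cdot\Omega|\ge c_\delta|k|^{-\upsilon}$ for all $k\in\Z^S\setminus\operatorname{span}_\R(k_0,\dots,k_{N-1})$, with $c_\delta,\upsilon>0$.
\end{itemize}
The constants in \emph{(a)} and \emph{(c)} do not depend on $\delta$.
\end{proposition}

The proof needs two lemmas. In both, $S_0\subset\Z$ is finite and $I^*\in(0,\infty)^{S_0}$. We write $Q^0$ for the function $Q$ of a torus supported in $S_0$.

\begin{lemma}\label{lem:powers}
Let $I=I^*$ and $D\in\N$. The vectors $\kappa\in D\Z^{S_0}$ such that $((Q^0)^r)_\kappa\neq0$ for some $r\ge1$ span $\R^{S_0}$.
\end{lemma}

\begin{proof}
Suppose that they are all orthogonal to some $w\ne0$. Let $\Gamma$ be the finite subgroup $(2\pi D^{-1}\Z/2\pi\Z)^{S_0}$ of $\T^{S_0}$. The power sum
\[
\sum_{\vartheta\in\Gamma}Q^0(\theta+\vartheta)^r=|\Gamma|\sum_{\kappa\in D\Z^{S_0}}((Q^0)^r)_\kappa e^{\ii\kappa\cdot\theta}
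\]
is then invariant under $\theta\mapsto\theta+tw$, for every $r\ge1$. By Newton's identities, the finite multiset $\{Q^0(\theta+tw+\vartheta)\}_{\vartheta\in\Gamma}$ does not depend on $t$. By continuity, $Q^0(\theta+tw)=Q^0(\theta)$ for all $\theta$ and $t$. Hence $q_{\theta+tw}=q_\theta$, which contradicts the injectivity of $\Psi$.
\end{proof}

Next we add to $S_0$ a set $\cL$ of distant sites, with amplitudes $z_L=\sqrt{I_L}$. We write $k=(\kappa,\gamma)\in\Z^{S_0}\times\Z^\cL$. Since $\Psi$ is analytic, $Q_{(\kappa,\gamma)}$ equals $\prod_Lz_L^{|\gamma_L|}$ times an analytic function of the actions.

\begin{lemma}\label{lem:high}
Let $\cL$ run through a sequence of sets of fixed cardinality with $\min_{L\in\cL}|L|\to\infty$. There is a neighborhood $\cU$ of $I^*$ such that the following limits hold at $I_\cL=0$, uniformly for $I_{S_0}\in\cU$.
\begin{itemize}
\item[(i)] For $L\in\cL$, the function $\Omega_L-L^2$ tends to $0$ together with its first derivatives in $I_{S_0}$. Moreover $(\partial_{I_{L'}}\Omega_L)_{L,L'\in\cL}\to-\mathrm{Id}$.
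\item[(ii)] Let $\gamma\ge0$ be a fixed multi-index on $\cL$ with $|\gamma|=r-1\ge2$, and let $X\to\infty$. Suppose that one site $d$ has $\gamma_d=1$ and $d/X\to-(r-2)$, and that $L/X\to1$ for the other sites in the support of $\gamma$. Then there is $c_\gamma\neq0$ such that, for every $\kappa\in\Z^{S_0}$,
\[
X^{2|\gamma|}\,z^{-\gamma}Q_{(\kappa,-\gamma)}\big|_{z=0}\longrightarrow c_\gamma\,((Q^0)^r)_\kappa .
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Uniform bounds.} The map $\Psi$ extends, as a bounded holomorphic function of $(\zeta,\bar\zeta)$, to a complex neighborhood of the torus $I^*$ in $\ell^2\times\ell^2$. This neighborhood does not depend on $\cL$. The $k$-th Fourier coefficient of $\theta\mapsto q_\theta$ is $Q_ke^{\ii\ell(k)x}$. Hence
\begin{equation}\label{cauchy}
|Q_k|+|(\bar Q)_k|\le Ce^{-c|k|}
\end{equation}
for $(I_{S_0},z)$ in a complex neighborhood of $(I^*,0)$, uniformly in $\cL$.

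By (B4), at $z=0$ we have $\|\partial_{\zeta_L}\Psi-e^{\ii Lx}\|_{H^2}\lesssim|L|$. The harmonic $\kappa$ of this function has spatial frequency $L+\ell(\kappa)$, so it is $O(1/|L|)$ for fixed $\kappa$. Together with \eqref{cauchy}, this gives
\begin{equation}\label{one}
\partial_{\zeta_L}Q\big|_{z=0}\to1\quad\text{in the Wiener algebra of }\T^{S_0}.
\end{equation}
After shrinking the complex neighborhood, we thus have $|Q_{\one_L}/z_L|\ge1/2$ for $\cL$ far along the sequence. By \eqref{harm},
\begin{equation}\label{ratio}
\Omega_L-L^2=(|Q|^2Q-2MQ)_{\one_L}\big/Q_{\one_L}
\end{equation}
is holomorphic and uniformly bounded there.

For real parameters the frequencies $\Omega_j$, $j\in S_0$, are also uniformly bounded. Indeed, Lemma \ref{lem:flow} and (B1) give $|e^{\ii t(\Omega_j-\Omega_j|_{z=0})}-1|\lesssim|z|$ for all $t\in[0,1]$.

\emph{Proof of (i).} By Montel's theorem it is enough to show that every subsequential limit of \eqref{ratio} equals $-z_L^2+O(|z|^4)$. We may assume that $Q$ converges to some $Q^\infty$, and we may compute with real parameters. The divisor in \eqref{harm} is
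\[
\textstyle\sum_L\gamma_LL^2-\big(\ell(\kappa)+\sum_L\gamma_LL\big)^2+O(1).
\]
For fixed $\kappa$ and $1\le|\gamma|\le2$ it tends to infinity in modulus, unless $\gamma=\one_L$ and $\ell(\kappa)=0$. For instance, for $\gamma=\one_L-\one_{L'}$ it equals $2(L-L')(L'-\ell(\kappa))+O(1)$, and the other cases are immediate. Therefore
\[
Q^\infty=Y_0+\sum_LY_Le^{\ii\theta_L}+Y_* .
\]
Here $Y_0$ and $Y_L$ are functions on $\T^{S_0}$, and $Y_L=\av{Y_L}=z_L(1+O(|z|^2))$ by \eqref{one}. The remainder $Y_*=O(|z|^3)$ contains only harmonics with $|\gamma|\ge3$. Up to $O(|z|^5)$, the limit of the numerator in \eqref{ratio} is the mean over $\T^{S_0}$ of
\[
2\Big(|Y_0|^2+\sum_{L'}|Y_{L'}|^2-M\Big)Y_L-|Y_L|^2Y_L .
\]
The harmonics with $\gamma=0$ in the identity $\av{|Q|^2}=M$ give $\av{|Y_0|^2+\sum|Y_{L'}|^2}=M+O(|z|^6)$. Since $Y_L=\av{Y_L}$, the numerator is $-z_L^3+O(|z|^5)$. It is divisible by $z_L$, and (i) follows.

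\emph{Proof of (ii).} Let $y_L=\lim L/X$ on the support of $\gamma$. For $0\le\alpha\le\gamma$ let $U_\alpha$ and $W_\alpha$ be the coefficients of $\bar\zeta_\cL^{\,\alpha}$ in the Taylor series of $Q$ and $\bar Q$ at $\zeta_\cL=0$. They are functions on $\T^{S_0}$, with $U_0=Q^0$ and $W_0=\overline{Q^0}$. The quantity in (ii) is $X^{2|\gamma|}(U_\gamma)_\kappa$.

Put $U=\sum U_\alpha\xi^\alpha$ and $W=\sum W_\alpha\xi^\alpha$, with formal variables $\xi_L$. The corrections to $\Omega$ and $M$ contain factors $\zeta_L\bar\zeta_L$, so they do not affect these coefficients. For $\alpha\ne0$ and $|\kappa|\le X^{1/2}$, equation \eqref{harm} and its conjugate give
\begin{align*}
-X^2\big(\alpha\cdot y^2+(\alpha\cdot y)^2+o(1)\big)(U_\alpha)_\kappa&=\big((U^2W-2MU)_\alpha\big)_\kappa,\\
X^2\big(\alpha\cdot y^2-(\alpha\cdot y)^2+o(1)\big)(W_\alpha)_\kappa&=\big((W^2U-2MW)_\alpha\big)_\kappa,
\end{align*}
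where $y^2=(y_L^2)_L$. By \eqref{cauchy}, the other harmonics are $O(e^{-c\sqrt X})$.

The first divisor never vanishes. The second does not vanish for $|\alpha|\ge2$. Indeed, if $\alpha$ has total weight $a\le r-2$ on the sites with $y_L=1$, then $\alpha\cdot y^2-(\alpha\cdot y)^2$ equals $a(1-a)$ when $\alpha_d=0$, and $a(2r-3-a)$ when $\alpha_d=1$. For $|\alpha|=1$ we have $W_\alpha\to1$ by \eqref{one}.

We argue by induction on $|\alpha|\ge1$ in the Wiener algebra. The terms on the right that are linear in $(U_\alpha,W_\alpha)$ are absorbed thanks to the factor $X^2$. We obtain
\[
X^{2|\alpha|}U_\alpha\to u_\alpha,\qquad X^{2|\alpha|-2}W_\alpha\to w_\alpha,
\]
and the terms containing $W_0$ or $M$ disappear in the limit. Put $u=Q^0+\sum_{\alpha\ne0}u_\alpha\xi^\alpha$ and $w=\sum_{\alpha\ne0}w_\alpha\xi^\alpha$, and let $D_a=\sum_Ly_L^a\,\xi_L\partial_{\xi_L}$. Then, at all orders $\alpha\le\gamma$,
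\begin{equation}\label{darboux}
-(D_2+D_1^2)u=u^2w,\qquad (D_2-D_1^2)w=uw^2,\qquad w=\sum_L\xi_L+O(|\xi|^2).
\end{equation}
These relations determine $u_\alpha$ and $w_\alpha$ recursively, as polynomials in $Q^0$.

The solution of \eqref{darboux} is given by a classical Darboux formula. Let $F=1+Q^0\sum_L\xi_L/(2y_L^2)$, and denote $D_1$ by a prime. For $Q^0\neq0$ set
\[
u=\frac{Q^0}F,\qquad w=\frac2{Q^0}\Big(F''-\frac{F'^2}F\Big).
\]
The operator $D_2-D_1^2$ annihilates $F$, $F'$ and $F''$. Hence
\[
(D_2+D_1^2)\frac1F=-\frac2{F^2}\Big(F''-\frac{F'^2}F\Big),\qquad
(D_2-D_1^2)\frac{F'^2}F=-\frac2F\Big(F''-\frac{F'^2}F\Big)^2,
\]
and \eqref{darboux} holds. Expanding $Q^0/F$, we get $u_\gamma=c_\gamma(Q^0)^r$ with $c_\gamma=(-1)^{|\gamma|}\frac{|\gamma|!}{\gamma!}\prod_L(2y_L^2)^{-\gamma_L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
\emph{Step 1: a periodic torus.} By (B1), finite-gap functions are dense in $H^s(\T)$. Moreover $I\mapsto\Omega$ is a local diffeomorphism on an open dense set. So we can choose $S_0$ with $|S_0|\ge N$, a point $I^*\in(0,\infty)^{S_0}$ and angles $\theta^*$ such that
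\[
\|q_{\theta^*}-\phi\|_{H^s}\le\mu/4,\qquad\det\partial_I\Omega(I^*)\ne0,\qquad\Omega^*:=\Omega(I^*)\in\Q^{S_0}.
\]
Take an even $D\ge10$ with $D\Omega^*\in2\Z^{S_0}$. Lemma \ref{lem:powers} gives linearly independent $\kappa_0,\dots,\kappa_{N-1}\in D\Z^{S_0}$ and integers $r_i\geq 1$ with $((Q^0)^{r_i})_{\kappa_i}\ne0$. Then $r_i=\sum_j(\kappa_i)_j$ is a multiple of $D$, so $r_i\ge10$. The integers $\ell(\kappa_i)$ and $\kappa_i\cdot\Omega^*$ are even.

Choose a neighborhood $\cU$ of $I^*$ on which these coefficients and the determinant stay away from zero, and on which $\|q_{\theta^*}-\phi\|_{H^s}\le\mu/3$. We take it small enough for Lemma \ref{lem:high} to apply to sets of at most $\sum r_i$ sites. The map $I\mapsto(\kappa_i\cdot(\Omega-\Omega^*))_i$ is a submersion at $I^*$. Choose $\eta_*$ so that every sufficiently $C^1$-small perturbation of this map attains on $\cU$ all values with entries in $[-4\eta_*,4\eta_*]$.

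\emph{Step 2: the distant sites.} Let $[\eta]$ be an integer nearest to $\eta$. For large $\tau$ consider the even integer
\[
E_i=\kappa_i\cdot\Omega^*+4\cdot9^i\tau^2+4[\eta].
\]
Let $X_i$ be the largest integer with $(r_i-2)X_i^2+d_i^2\le E_i$, where $d_i=\ell(\kappa_i)-(r_i-2)X_i$. The difference of the two sides is even and is $O(X_i)$. By Lagrange's theorem it equals $2(m_1^2+\dots+m_4^2)$, with integers $m_l=O(\sqrt{X_i})$.

Consider the list formed by the eight numbers $X_i\pm m_l$, by $r_i-10$ copies of $X_i$, and by $d_i$. It has $r_i-1$ entries. Their sum is $\ell(\kappa_i)$, and the sum of their squares is $E_i$. Let $\gamma_i$ be the multi-index that counts the entries of this list, and let $\cL$ be the set of all the entries of all the lists.

The $d_i$ are the only negative entries. They are distinct for large $\tau$, because $d_i^2/\tau^2\to4\cdot9^i(r_i-2)/(r_i-1)$. Therefore $S=S_0\cup\cL$ and $k_i=(\kappa_i,-\gamma_i)$ satisfy \eqref{ki}. We let $\tau\to\infty$ along a subsequence on which the pattern of coincidences among the entries is constant.

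\emph{Step 3: exact resonance.} By Lemma \ref{lem:high}(i), at $I_\cL=0$ we have
\[
k_i\cdot\Omega+2R_i=\kappa_i\cdot(\Omega_{S_0}-\Omega^*)+4(\eta-[\eta])+o(1)\quad\text{in }C^1(\cU).
\]
So for large $\tau$ these $N$ functions have a common zero $I^0\in\cU$, at which their differentials in $I_{S_0}$ are independent. The matrix $\partial_I\Omega$ on $S$ is symmetric. By Lemma \ref{lem:high}(i), at $(I^0,0)$ it is close to the block diagonal matrix with blocks $\partial_{I_{S_0}}\Omega_{S_0}$ and $-\mathrm{Id}$, so it is invertible. By Lemma \ref{lem:high}(ii), $Q_{k_i}=z^{\gamma_i}C_i(I)$ with $C_i$ analytic and $C_i(I^0,0)\neq0$. We now fix $\tau$.

\emph{Step 4: the amplitudes.} By the implicit function theorem we can keep $k_i\cdot\Omega=-2R_i$ for all small $I_\cL$, by adjusting $I_{S_0}$ analytically. Fix small positive values of $z_L$ for $L\notin\{d_0,\dots,d_{N-1}\}$. Then $|Q_{k_i}|=z_{d_i}\big(C_i'+O(\sum_lz_{d_l}^2)\big)$ with $C_i'>0$. Take $z_{d_i}=\delta g_i/(2C_i')$. This gives (a), (b) and $2|Q_{k_i}|=\delta(g_i+O(\delta))$.

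It remains to obtain (d) and the phases in (c). Integer vectors outside the span of the $k_i$ stay at a positive distance from it. By the Borel--Cantelli lemma, (d) therefore holds for almost every $\Omega$ in the affine space $\{k_i\cdot\Omega=-2R_i\ \forall i\}$. Since $I\mapsto\Omega$ is a local diffeomorphism, an arbitrarily small change of $I$ gives (d) and preserves the other properties. Finally take $\theta^0=\theta^*$ on $S_0$, and choose each $\theta^0_{d_i}$ so that $Q_{k_i}e^{\ii k_i\cdot\theta^0}\in\ii\R_+$.
\end{proof}

\subsection{Normal form}\label{sec:NF}
We fix the objects given by Proposition \ref{prop:torus}, and the sets $\Lambda$ of Lemma \ref{lem:Lambda} with the same $\eta$ and $\tau$. For a constant $A>0$ we put
\[
\eps=Ap^{-s},
\]
and we fix an integer $J>s+3$. From now on $o(1)$ refers to $p\to\infty$ with $\delta$ fixed. Constants may depend on $\delta$ unless we say otherwise.

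On functions with zero mean in $y$, the linearization of \eqref{G} along a finite-gap solution is
\begin{equation}\label{lin}
-\ii\partial_tv=-\Delta_\omega v+Vv+P\bar v,\qquad V=2(|Q|^2-M),\qquad P=Q^2 ,
\end{equation}
where $V$ and $P$ are evaluated at $\theta+\Omega t+x\bj$. Note that $\av V=0$. Let $e_n=e^{\ii(n^xx+n^yy)}$. We first find approximate solutions attached to the modes of $\Lambda$. For small tori, related expansions appear in \cite{MP,GHHMP,Chen}.

\begin{lemma}\label{lem:floquet}
For $n\in\Lambda$ there are smooth functions $f_n^+$, $f_n^-$, $\lambda_n$ of $\zeta\in\C^S$ with the following properties. All estimates hold in every $C^r$ norm on bounded sets.
\begin{itemize}
\item[(i)] $f^+_n=1+O(p^{-1})$ and $f^-_n=O(p^{-2})$. The function $\lambda_n$ has only harmonics with $\ell(k)=\sum_jk_j=0$, and
\[
\lambda_n=\frac{\mathfrak a}{(n^x)^2}-\frac{\av{|Q|^4}}{2|n|_\omega^2}+O(p^{-3}),
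\]
where the function $\mathfrak a$ does not depend on $n$ or $p$.
\item[(ii)] If $-\ii\dot z=(|n|_\omega^2+\lambda_n)z$ along an orbit of the torus, then $zf^+_ne_n+\bar zf_n^-\bar e_n$ solves \eqref{lin} up to $O(p^{-J}|z|)$ in $\cX$.
\item[(iii)] On a torus with $I\in(0,\infty)^S$, the mean of $\operatorname{Im}\lambda_n$ over $\T^S$ is $O(p^{-J})$.
\end{itemize}
\end{lemma}

\begin{proof}
Substitute the function in (ii) into \eqref{lin}, and normalize $\av{f^+}=1$. We obtain the equations
\begin{align*}
\lambda&=\av{Vf^++P\overline{f^-}},\\
f^+&=1+(2\ii n^x\partial_x)^{-1}\big[(V-\lambda-\cD-\partial_x^2)f^++P\overline{f^-}\big],\\
f^-&=-(2|n|_\omega^2)^{-1}\big[(2\ii n^x\partial_x+V+\bar\lambda-\cD-\partial_x^2)f^-+P\overline{f^+}\big].
\end{align*}
The first equation says that the bracket in the second has zero $x$-average, so that $\partial_x^{-1}$ can be applied to it. The operators $\cD$ and $\partial_x$ are smooth vector fields on $\C^S$, and $|n^x|\sim|n|_\omega\sim p$. Iterate the equations starting from $f^+=1$, $f^-=0$. Each step gains a factor $p^{-1}$ and loses two derivatives, so $J+3$ steps give (ii). The iterates $f^+$ and $\lambda$ are invariant under $\zeta\mapsto e^{\ii\varphi}\zeta$.

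The expansions are
\[
f^+=1+\frac{\partial_x^{-1}V}{2\ii n^x}+\frac{f_2}{(n^x)^2}+O(p^{-3}),\qquad f^-=-\frac P{2|n|_\omega^2}+O(p^{-3}),
\]
with $f_2$ independent of $n$. Since $\av V=\av{V\partial_x^{-1}V}=0$, we get (i) with $\mathfrak a=\av{Vf_2}$.

Equation \eqref{lin} conserves $\|v_m\|_{L^2}^2-\|v_{-m}\|_{L^2}^2$ for each $m\neq0$. Applied to the approximate solution, this gives $\Omega\cdot\partial_\theta\log\av{|f^+|^2-|f^-|^2}=2\operatorname{Im}\lambda+O(p^{-J})$. Integrating over $\T^S$ gives (iii).
\end{proof}

We now retune the torus and remove the dependence of $\lambda_n$ on the angles. This is the only place where cases (R) and (I) behave differently.

\begin{lemma}\label{lem:tune}
For large $p$ there are actions $I=I^\delta+o(1)$, real numbers $\nu_n=|n|_\omega^2+O(p^{-2})$ and smooth functions $\chi_n=\av{\chi_n}$ on $\T^S$, for $n\in\Lambda$, such that
\begin{gather}
k_i\cdot\Omega(I)=\nu_{\ta_i}+\nu_{\tb_i}-\nu_{\ta_{i+1}},\label{res}\\
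\sup_{\T^S}\big||n|_\omega^2+\lambda_n-\nu_n-\cD\chi_n\big|=o(\eps),\qquad\|\chi_n\|_{C^1}\le C\delta+o(1),\label{chi}
\end{gather}
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
In case (I) we have $\lambda_n=O(p^{-2})=o(\eps)$. We take $\nu_n=|n|_\omega^2$ and $\chi_n=0$. The right side of \eqref{res} then tends to $-2R_i$, and Proposition \ref{prop:torus}(b) allows us to solve \eqref{res}.

In case (R) let $\nu_n(I)$ be $|n|_\omega^2$ plus the mean of $\operatorname{Re}\lambda_n$. By Lemmas \ref{lem:Lambda} and \ref{lem:floquet}, equation \eqref{res} reads
\begin{equation}\label{res2}
k_i\cdot\Omega(I)=-2R_i+p^{-2}\big(\mathfrak a_0(I)-\mathfrak b(I)h_i(t_0)+O(p^{-\beta})\big),\qquad \mathfrak b=\frac12\int_{\T^S}|Q|^4\ge\frac{M^2}2 .
\end{equation}
Here $\mathfrak a_0$ does not depend on $i$, because $|\ta_i^x|\approx p$ and $|\tb_i^x|\approx2p$ for all $i$. The correction is $O(p^{-2})$ in $C^1$, so there is a solution $I=I^\delta+O(p^{-2})$.

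Take $\upsilon$ valid in both (P2) and Proposition \ref{prop:torus}(d), and define
\[
\chi_n=\sum_{0<|k|\le p^{\beta/(2\upsilon+2)}}\frac{(\lambda_n)_k}{k\cdot\Omega(I)}\,e^{\ii k\cdot\theta},
\]
where only the $k$ with $\ell(k)=\sum_jk_j=0$ are included. The first estimate in \eqref{chi} follows from the smoothness of $\lambda_n$ and from Lemma \ref{lem:floquet}(iii). To bound $\chi_n$ we split the sum.

If $k$ is not in the span of the $k_i$, then $|k\cdot\Omega(I)|\ge\frac12c_\delta|k|^{-\upsilon}$. These terms contribute $O(p^{-2})$.

Otherwise $k=\sum c_ik_i$. By \eqref{ki}, the $c_i=-k_{d_i}$ are integers and $\sum c_i=0$. If $\sum c_iR_i\ne0$, then \eqref{res2} gives $|k\cdot\Omega(I)|\ge1$, since the $R_i$ are integers. These terms also contribute $O(p^{-2})$. If $\sum c_iR_i=0$, then \eqref{res2} and (P2) give
\[
|k\cdot\Omega(I)|=p^{-2}\Big|\mathfrak b\sum_ic_ih_i(t_0)+O(|k|p^{-\beta})\Big|\gtrsim p^{-2}|k|^{-\upsilon},
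\]
with a constant independent of $\delta$ once $p$ is large. In this case $k_{d_i}\ne0$ for some $i$, so $(\lambda_n)_k$ vanishes when $\zeta_{d_i}=0$. The function $p^2\lambda_n$ is bounded in every $C^r$ norm on bounded subsets of $\C^S$, and $|\zeta_{d_i}|\lesssim\delta$. Hence $|(\lambda_n)_k|\le C_r\,\delta p^{-2}|k|^{-r}$ for all $r$, with $C_r$ independent of $\delta$. These terms contribute at most $C\delta$.
\end{proof}

From now on $Q$, $q_\theta$ and $\Omega$ refer to the torus of Lemma \ref{lem:tune}. As in \cite{GHHMP}, we avoid the low transverse modes by working on a sublattice. Let $\cX_G$ be the space of $v\in\cX$ with $v_m=0$ unless $m\in G\Z\setminus\{0\}$.

\begin{lemma}\label{lem:norm}
For large $p$ there are norms $\|\cdot\|_\theta$ on $\cX_G$, for $\theta\in\T^S$, which are uniformly equivalent to $\|\cdot\|_\cX$ and satisfy
\[
\|v\|_\theta\le(1+C|\theta-\theta'|)\|v\|_{\theta'},\qquad\|d\cF^1(q_\theta)v\|_{\theta+\Omega}\le(1+C\eps)\|v\|_\theta .
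\]
\end{lemma}

\begin{proof}
For $m\ge G$ put $w=(v_m,\overline{v_{-m}})$. Equation \eqref{lin} becomes
\[
-\ii\partial_tw=\mathsf J(\mathsf A+Z)w,\qquad \mathsf J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \mathsf A=-\partial_x^2+\omega^2m^2,\qquad Z=\begin{pmatrix}V&P\\\bar P&V\end{pmatrix}.
\]
Consider more generally a smooth family $Z(\theta)$ of bounded self-adjoint operators on $L^2\times L^2$, with block diagonal part $Z^d$ and off-diagonal part $Z^o$. Set
\[
B=-\int_0^\infty e^{-t\mathsf A}Z^oe^{-t\mathsf A}\,dt .
\]
This operator is self-adjoint and anticommutes with $\mathsf J$. It satisfies $\mathsf AB+B\mathsf A=-Z^o$, so it preserves the domain of $\mathsf A$. Also $\|B\|_{C^r}\lesssim m^{-2}\|Z^o\|_{C^r}$, in operator norm.

We have $e^B\mathsf Je^B=\mathsf J$. Hence the substitution $w=e^B\tilde w$ gives an equation of the same form, with
\[
\tilde Z=e^BZe^B-\int_0^1e^{tB}Z^oe^{tB}\,dt-e^B\mathsf J\,\cD e^B .
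\]
The last term is self-adjoint, as one sees by differentiating $e^B\mathsf Je^B=\mathsf J$. Moreover $\|\tilde Z-Z^d\|_{C^r}\lesssim m^{-2}\|Z^o\|_{C^{r+1}}$.

After $J$ steps we obtain a substitution $w=T_m(\theta)\tilde w$, with $T_m=\mathrm{Id}+O(m^{-2})$ in $C^1$, for which the off-diagonal part is $O(m^{-2J})$. The block diagonal part of the generator is self-adjoint. So $\|\tilde w\|_{L^2}$ grows by a factor at most $1+Cm^{-2J}$ in unit time. Since $m^{-2J}\le p^{-J}\le\eps$, we can take
\[
\|v\|_\theta=\sum_{m\ge G}\big\|T_m(\theta)^{-1}(v_m,\overline{v_{-m}})\big\|_{L^2}.\qedhere
\]
\end{proof}

\subsection{Quasi-resonant model}\label{sec:model}
The amplitudes $\alpha_i$ of the modes $\ta_i$ and $\beta_i$ of the modes $\tb_i$ will follow a real solution of
\begin{equation}\label{toy}
\dot\alpha_i=g_{i-1}\alpha_{i-1}\beta_{i-1}-g_i\bar\beta_i\alpha_{i+1},\qquad\dot\beta_i=-g_i\bar\alpha_i\alpha_{i+1},\qquad g_{-1}=g_N=0 .
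\end{equation}
We write $c=(c_n)_{n\in\Lambda}$ for the vector of all amplitudes, and $\Sigma(c)=\sum_{n\in\Lambda}|\hat n|^{2s}|c_n|^2$.

\begin{lemma}\label{lem:toy}
For every $N\ge2$ there are $g_0,\dots,g_{N-1}>0$, a time $T_0>0$ and a real solution $c^0$ of \eqref{toy} such that $c^0(0)\neq0$ and
\[
\Sigma(c^0(T_0))\ge c_sN^{|s-1|}\,\Sigma(c^0(0))
\]
for all $t_0\in[3,4]$. The constant $c_s>0$ depends only on $s$.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_N$ solve
\begin{equation}\label{xi}
\dot\xi_i=g_{i-1}\beta_i\tanh\xi_{i-1}-g_i\beta_{i+1}\tanh\xi_{i+1},\qquad\xi_i(0)=0,\qquad\beta_i:=\prod_{l>i}\sech\xi_l ,
\end{equation}
with the conventions $\tanh\xi_0=1$ and $\beta_N=1$. The vector field is bounded, so the solution is global. Put $\alpha_i=\beta_i\tanh\xi_i$. A telescoping sum gives $\frac d{dt}\log\beta_i=-g_i\beta_{i+1}\tanh\xi_i\tanh\xi_{i+1}$, which is the second equation in \eqref{toy}. The first follows by differentiating $\alpha_i$ and using $\beta_i\sech\xi_i=\beta_{i-1}$. Moreover $\beta_i^2=\sum_{l\le i}\alpha_l^2$.

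We claim that $g$ and $T_0$ can be chosen to make $\xi_N(T_0)$ exceed any given number. For $N=1$ we have $\xi_1=g_0t$. For $N>1$, replacing $\tanh\xi_1$ by $1$ in the equations for $\xi_2,\dots,\xi_N$ gives the system \eqref{xi} of length $N-1$. Choose $g_1,\dots,g_{N-1}$ and $T_0$ for this system by induction, and let $g_0\to\infty$. The derivatives $\dot\xi_2,\dots,\dot\xi_N$ are bounded independently of $g_0$. So $\beta_1\ge c>0$ on $[0,T_0]$, and $\dot\xi_1\ge cg_0-g_1$. Hence $\tanh\xi_1\to1$ on $(0,T_0]$, and the claim follows from Gronwall's lemma.

We thus have a solution that starts from $\alpha_0=\beta_0=\dots=\beta_{N-1}=1$ and $\alpha_1=\dots=\alpha_N=0$, and that satisfies $\alpha_N(T_0)^2\ge1-1/N$. At time $T_0$ we then have $\beta_i^2\le1/N$ for $i<N$. By \eqref{sizes}, $\Sigma\sim N$ at time $0$ and $\Sigma\sim N^s$ at time $T_0$. This proves the lemma for $s>1$. For $s<1$ we use the reversed solution $(\alpha,-\beta)(T_0-t)$.
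\end{proof}

From now on, the $g_i$ in Proposition \ref{prop:torus} are those of Lemma \ref{lem:toy}. We put
\[
T=\lfloor T_0/(\eps\delta)\rfloor,\qquad\theta^*(t)=\theta^0+\Omega t,\qquad\varphi_i(t)=2\av Q(\theta^*(t))\,e^{-\ii k_i\cdot\Omega t}.
\]
Let $c(t)$ solve the following system, with $c(0)=c^0(0)$. Each triangle $(\ta,\tb,\ta')=(\ta_i,\tb_i,\ta_{i+1})$ contributes the terms
\begin{equation}\label{ode}
\begin{aligned}
\eps\,\bar\varphi_i\,e^{\chi_\ta+\chi_\tb-\chi_{\ta'}}\,c_\ta c_\tb&\quad\text{to }-\ii\dot c_{\ta'},\\
\eps\,\varphi_i\,e^{\chi_{\ta'}+\bar\chi_\tb-\chi_\ta}\,c_{\ta'}\bar c_\tb&\quad\text{to }-\ii\dot c_\ta,\\
\eps\,\varphi_i\,e^{\chi_{\ta'}+\bar\chi_\ta-\chi_\tb}\,c_{\ta'}\bar c_\ta&\quad\text{to }-\ii\dot c_\tb,
\end{aligned}
\end{equation}
where the $\chi_n$ are evaluated at $\theta^*(t)$.

\begin{lemma}\label{lem:avg}
If $\delta$ is small and $p$ is large, then $c$ is defined on $[0,T]$ and
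\[
\sup_{[0,T]}|c(t)-c^0(\eps\delta t)|\le C\delta+o(1),
\]
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
We have $\varphi_i=\sum_{\ell(k)=0}2Q_ke^{\ii k\cdot\theta^0}e^{\ii(k-k_i)\cdot\Omega t}$. By Proposition \ref{prop:torus}(c), the term $k=k_i$ equals $\ii\delta g_i+O(\delta^2)+o(1)$.

Consider next the $k\ne k_i$ with $Q_k\ne0$ and $(k-k_i)\cdot\Omega(I^\delta)=0$. By Proposition \ref{prop:torus}(d) and \eqref{ki}, we have $k=\sum m_lk_l$ with integers $m_l=-k_{d_l}$ whose sum is $1$. If $\sum|m_l|=1$, then $k=k_l$ with $R_l=R_i$, and so $k=k_i$. Therefore $\sum_l|k_{d_l}|\ge2$. These coefficients vanish to second order in $(\zeta_{d_l})_l$, and their absolute values add up to $O(\delta^2)$, uniformly in $\delta$.

For each remaining $k$, the frequency $(k-k_i)\cdot\Omega$ has a nonzero limit as $p\to\infty$. We argue on an interval where $|c(t)-c^0(\eps\delta t)|\le1$. There $\dot c=O(\eps)$, and $\cD\chi_n=o(1)$ by \eqref{chi}. Since $\eps T\le T_0/\delta$, an integration by parts shows that each such harmonic contributes $o(1)$ to the integrated form of \eqref{ode}. The $Q_k$ are uniformly summable, so all of them together contribute $o(1)$.

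Finally, the exponentials of the $\chi_n$ equal $1+O(\delta)+o(1)$. In the time variable $\eps\delta t\in[0,T_0]$, the function $c$ therefore solves the integrated form of \eqref{toy} up to $O(\delta)+o(1)$. Gronwall's lemma and a continuity argument conclude the proof.
\end{proof}

\subsection{Approximation argument}\label{sec:approx}
The true solution may drift along the torus. We therefore build an approximate solution that depends on a free angle $\theta$. Put
\[
z_n(t,\theta)=\eps c_n(t)e^{\ii\nu_nt+\chi_n(\theta)},\qquad v^{(1)}(t,\theta)=\sum_{n\in\Lambda}\big(z_nf_n^+e_n+\bar z_nf_n^-\bar e_n\big),
\]
where $f_n^\pm$ is evaluated at $\theta+x\bj$.

\begin{lemma}\label{lem:residual}
There is a smooth function $v(t,\theta)=v^{(1)}+v^{(2)}\in\cX_G$ with
\[
\|v\|_\cX+\|\partial_\theta v\|_\cX\lesssim\eps,\qquad\|v^{(2)}\|_\cX=o(\eps),\qquad\|v^{(2)}\|_{H^s}=o(1),
\]
and with the following property. For every $\vartheta\in\R^S$, set $\theta(t)=\theta^*(t)+\vartheta$. Then $U(t)=q_{\theta(t)}+v(t,\theta(t))$ solves \eqref{G} on $[0,T]$ up to an error whose norm in $\cX$ is at most $C\eps^2|\vartheta|+o(\eps^2)$.
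\end{lemma}

\begin{proof}
All the functions below have boundedly many $y$-frequencies, and we estimate them in $L^\infty$. For $v$ with zero mean in $y$, the function $q_{\theta(t)}+v$ solves \eqref{G} if and only if
\[
-\ii\partial_tv+\Delta_\omega v-Vv-P\bar v=2Q\big(|v|^2-M(v)\big)+\bar Qv^2+\big(|v|^2-2M(v)\big)v .
\]
By Lemma \ref{lem:floquet} and \eqref{chi}, the left side evaluated at $v^{(1)}$ is
\begin{equation}\label{left}
-\ii\eps\sum_{n\in\Lambda}\dot c_n\,e^{\ii\nu_nt+\chi_n}e_n+o(\eps^2).
\end{equation}
Since $v^{(1)}=\sum z_ne_n+O(\eps/p)$, the right side is
\begin{equation}\label{right}
2Q\sum_{n\ne n'}z_n\bar z_{n'}e_{n-n'}+\bar Q\sum_{n,n'}z_nz_{n'}e_{n+n'}+o(\eps^2).
\end{equation}
The diagonal terms have been cancelled by $M(v)$.

Expand $Q$ and $\bar Q$ in Fourier series in $x$, with index $l$. The part with $|l|>p^{1/2}$ contributes $o(\eps^2)$. Every other term in \eqref{right} has the form
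\[
\eps^2\,b(t,\theta)\,e^{\ii(|n|_\omega^2\pm|n'|_\omega^2)t}\,e_{n\pm n'+(l,0)},
\]
where $b$ and its first derivatives in $t$ and $\theta$ are $O((1+|l|)^{-2})$. The corresponding divisors $|n|_\omega^2\pm|n'|_\omega^2-|n\pm n'+(l,0)|_\omega^2$ are
\[
-2(n,n')_\omega-2l(n+n')^x-l^2\qquad\text{and}\qquad 2(n-n',n')_\omega-2l(n-n')^x-l^2 .
\]
By (P1), they have modulus $\gtrsim p^2$ unless the pair $n,n'$ comes from one of the $N$ triangles. In that case the scalar product is $O(1)$ and $|(n\pm n')^x|\sim p$. So the modulus is $\gtrsim p$ unless $l=0$.

The terms that come from a triangle and have $l=0$ are
\[
2\av{\bar Q}\,z_{\ta_i}z_{\tb_i}e_{\ta_{i+1}},\qquad2\av Q\,z_{\ta_{i+1}}\bar z_{\tb_i}e_{\ta_i},\qquad2\av Q\,z_{\ta_{i+1}}\bar z_{\ta_i}e_{\tb_i}.
\]
By \eqref{res} and \eqref{ode}, their sum equals the main term of \eqref{left} when $\vartheta=0$. In general the difference is $O(\eps^2|\vartheta|)$, because the $\chi_n$ are bounded in $C^1$.

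Let $v^{(2)}$ be the sum of all the other terms, each divided by its divisor. Then $v^{(2)}$ and $\partial_\theta v^{(2)}$ are $O(\eps^2/p)$, and $\|v^{(2)}\|_{H^s}\lesssim\eps^2p^{s-1}=o(1)$. Applying $-\ii\partial_t+\Delta_\omega$ to $v^{(2)}$ reproduces these terms up to $O(\eps^2/p)$. The other contributions of $v^{(2)}$ to the equation are also $O(\eps^2/p)$. Finally $v^{(2)}\in\cX_G$, because the $n^y$ are distinct positive multiples of $G$.
\end{proof}

\begin{proposition}[Approximation argument]\label{prop:approx}
Let $u$ be the solution of \eqref{G} with $u(0)=q_{\theta^0}+v(0,\theta^0)$. There are angles $\theta_t$, for $t=0,1,\dots,T$, such that
\[
\max_{t}\big\|u(t)-q_{\theta_t}-v(t,\theta_t)\big\|_\cX=o(\eps).
\]
\end{proposition}

\begin{proof}
The solution is smooth, and its $y$-frequencies stay in $G\Z$. At integer times let $u^0(t)$ be its mean in $y$, and let $\theta_t\in\R^S$ be the arguments of the coordinates $\Phi_j(u^0(t))$, $j\in S$. The lift $\theta_t$ is chosen closest to $\theta_{t-1}+\Omega$, with $\theta_0=\theta^0$. Put $I_j=0$ for $j\notin S$, and define
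\begin{gather*}
D_t=\big\|\big(|\Phi_j(u^0(t))|-\sqrt{I_j}\big)_{j\in\Z}\big\|_{\ell^2},\qquad r_t=u(t)-u^0(t)-v(t,\theta_t)\in\cX_G,\\
\cE_t=\eps^{-1}\big(D_t+\|r_t\|_{\theta_t}\big)+|\theta_t-\theta^*(t)| .
\end{gather*}
Then $\cE_0=0$. Suppose that $\cE_t\le1$. The actions $I_j$, $j\in S$, are bounded below uniformly in $p$, so the angles are well defined. By (B1), the difference $w_t=u^0(t)-q_{\theta_t}$ satisfies $\|w_t\|_{L^2}\lesssim D_t$. We use the abbreviation $\varrho_t=\eps^2(\cE_t+o(1))$, where $o(1)$ is uniform in $t$.

Lemmas \ref{lem:flow} and \ref{lem:residual} give, in $\cX$,
\[
\cF^1\big(q_{\theta_t}+v(t,\theta_t)\big)=q_{\theta_t+\Omega}+v(t+1,\theta_t+\Omega)+O(\varrho_t).
\]
We have $\|w_t+r_t\|_\cX\lesssim\eps\cE_t$ and $\|v\|_\cX\lesssim\eps$, and the second differential of $\cF^1$ is bounded. Hence
\begin{align*}
u(t+1)&=\cF^1\big(q_{\theta_t}+v(t,\theta_t)\big)+d\cF^1(q_{\theta_t})[w_t+r_t]+O(\varrho_t),\\
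\cF^1u^0(t)&=q_{\theta_t+\Omega}+d\cF^1(q_{\theta_t})w_t+O(\varrho_t).
\end{align*}
The map $d\cF^1(q_{\theta_t})$ preserves both $\cX_G$ and the functions independent of $y$. Combining the three identities and projecting, we obtain
\begin{align}
u^0(t+1)&=\cF^1u^0(t)+O(\varrho_t),\label{mean}\\
u(t+1)-u^0(t+1)&=v(t+1,\theta_t+\Omega)+d\cF^1(q_{\theta_t})r_t+O(\varrho_t).\label{osc}
\end{align}

The one dimensional flow preserves every $|\Phi_j|$. So \eqref{mean} gives $D_{t+1}\le D_t+C\varrho_t$. It also gives $u^0(t+1)=q_{\theta_t+\Omega}+O(D_t+\varrho_t)$, and hence
\[
|\theta_{t+1}-\theta_t-\Omega|\lesssim D_t+\varrho_t\lesssim\varrho_t/\eps .
\]
Since $\|\partial_\theta v\|_\cX\lesssim\eps$, it follows from \eqref{osc} that $r_{t+1}=d\cF^1(q_{\theta_t})r_t+O(\varrho_t)$. By Lemma \ref{lem:norm},
\[
\|r_{t+1}\|_{\theta_{t+1}}\le(1+C\eps)\|r_t\|_{\theta_t}+C\varrho_t .
\]
Adding these estimates, we get $\cE_{t+1}\le(1+C\eps)\cE_t+o(\eps)$. As $\eps T\le T_0/\delta$, induction gives $\cE_t\le e^{CT_0/\delta}\,o(1)$ for all $t\le T$. For large $p$ this justifies the assumption $\cE_t\le1$ and proves the proposition.
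\end{proof}

\subsection{Growth of Sobolev norms for NLS solutions}\label{sec:growth}

\begin{proof}[Proof of Theorems \ref{thm:R} and \ref{thm:I}]
Let $\phi$, $\mu$ and $\cK$ be given. We choose the parameters in the following order.
\begin{enumerate}
\item Take $N$ with $c_sN^{|s-1|}\ge(8\cK/\mu)^2$. Lemma \ref{lem:toy} gives $g$, $T_0$ and $c^0$.
\item Proposition \ref{prop:torus} gives $\eta_*$. Lemma \ref{lem:Lambda} gives $t_0$ and $\eta$. Proposition \ref{prop:torus} then gives $\tau$, $S$ and the $k_i$.
\item Define $A$ by $A^2\Sigma(c^0(0))=(\mu/4)^2$, so that $A^2\Sigma(c^0(T_0))\ge4\cK^2$.
\item Take $\delta$ small, and finally take $p$ large.
\end{enumerate}
Let $u$ be the solution in Proposition \ref{prop:approx}. Below, the constants in $O(\delta)$ do not depend on $\delta$.

The modes of $\Lambda$ have distinct positive $y$-frequencies, and $\eps|n|_\omega^s=A|\hat n|^s+o(1)$. By Lemma \ref{lem:floquet}(i), \eqref{chi} and Lemma \ref{lem:residual},
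\[
\|v(0,\theta^0)\|_{H^s}=A\,\Sigma(c^0(0))^{1/2}+O(\delta)+o(1)=\mu/4+O(\delta)+o(1).
\]
Also $\|q_{\theta^0}-\phi\|_{H^s}\le\mu/2+o(1)$. Hence $\|u(0)-\phi\|_{H^s}\le\mu$.

The norm of $\cX$ controls every Fourier coefficient. So Proposition \ref{prop:approx} and Lemma \ref{lem:avg} show that, for $n\in\Lambda$,
\[
|\hat u(T,n)|=|z_n(T,\theta_T)|+o(\eps)=\eps\big(|c_n^0(T_0)|+O(\delta)+o(1)\big).
\]
Therefore
\[
\|u(T)\|_{H^s}^2\ge\sum_{n\in\Lambda}|n|_\omega^{2s}|\hat u(T,n)|^2=A^2\Sigma(c^0(T_0))+O(\delta)+o(1)\ge\cK^2 .
\]

It remains to prove the last bound in \eqref{main}. At integer times, $u(t)$ is within $O(\eps)$ of $\mathcal T(q_{\theta^0})$ in $\cX$, and hence in $L^2$. By Lemma \ref{lem:flow} the same holds for all $t\in[0,T]$. The torus $\Phi(\mathcal T(\phi))$ is compact in $\ell^2$. By the continuity of $\Phi$ and $\Psi$, the torus $\mathcal T(q_{\theta^0})$ is therefore as close as we wish to $\mathcal T(\phi)$ in $L^2$, provided that $q_{\theta^0}$ is close enough to $\phi$. Running the argument with a smaller $\mu$ gives all of \eqref{main}. Finally, $e^{2\ii M(u)t}u$ solves \eqref{NLS} and satisfies the same bounds.
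\end{proof}

\begin{thebibliography}{99}
\bibitem{Bou93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.
\bibitem{Bou00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.
\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906 (2026).
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
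\bibitem{FGL} E. Faou, L. Gauckler, C. Lubich, \emph{Sobolev stability of plane wave solutions to the cubic nonlinear Schr\"odinger equation on a torus}, Comm. Partial Differential Equations 38 (2013), 1123--1140.
\bibitem{Giu} F. Giuliani, \emph{Sobolev instability in the cubic NLS equation with convolution potentials on irrational tori}, arXiv preprint (2023).
\bibitem{GG} F. Giuliani, M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, Nonlinear Anal. 220 (2022).
\bibitem{GS} F. Giuliani, R. Scandone, \emph{Energy cascade and Sobolev norms inflation for the quantum Euler equations on tori}, arXiv preprint (2024).
\bibitem{GKbook} B. Gr\'ebert, T. Kappeler, \emph{The defocusing NLS equation and its normal form}, European Mathematical Society, Z\"urich, 2014.
\bibitem{Gua14} M. Guardia, \emph{Growth of Sobolev norms in the cubic nonlinear Schr\"odinger equation with a convolution potential}, Comm. Math. Phys. 329 (2014), 405--434.
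\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero, M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023); arXiv:1810.03694.
\bibitem{GK15} M. Guardia, V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.
\bibitem{Hani} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.
\bibitem{KST} T. Kappeler, B. Schaad, P. Topalov, \emph{Semi-linearity of the nonlinear Fourier transform of the defocusing NLS equation}, Int. Math. Res. Not. (2016); arXiv:1505.04455.
\bibitem{MP} A. Maspero, M. Procesi, \emph{Long time stability of small finite gap solutions of the cubic nonlinear Schr\"odinger equation on $\T^2$}, J. Differential Equations 265 (2018); arXiv:1710.08168.
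\bibitem{SW} G. Staffilani, B. Wilson, \emph{Stability of the cubic nonlinear Schr\"odinger equation on an irrational torus}, SIAM J. Math. Anal. 52 (2020); arXiv:1806.01635.
\bibitem{Zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974), 189--201.
\end{thebibliography}

\end{document}
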